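\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\DeclareMathOperator{\exc}{ex}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{The mixing time of asymmetric exclusion on a cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exclusion processes on a cycle of $n$ sites whose jump law has finite range and nonzero mean. At positive density these chains are predicted to mix in time $n^{3/2}$, which is known when every jump is one step to the right. We prove the prediction up to powers of $\log n$ for all irreducible jump laws, and for perturbations which need be neither monotone nor translation invariant. We also show that the spectral gap is at least $cn^{-3/2}$. The proof rests on a partial grand coupling, in which the chain forgets all of its initial state except a few heights.
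\end{abstract}

\maketitle

\section{Introduction}

The exclusion process is a basic model of transport. Place $N$ particles on the cycle $\Z_n=\Z/n\Z$, with at most one on each site. A particle at $x$ jumps to $x+y$ at rate $p(y)$, provided that this site is empty. The uniform distribution is stationary. The chain is called the TASEP when $p$ is supported on $\{1\}$, and the ASEP when $p$ is supported on $\{-1,1\}$ with $p(1)\neq p(-1)$.

Suppose that $N/n$ stays away from $0$ and $1$. The symmetric nearest-neighbour chain then mixes in time of order $n^2\log n$~\cite{Lac}. A drift is expected to bring this down to $n^{3/2}$, the time scale of the Kardar--Parisi--Zhang class, whatever the details of $p$. Bethe ansatz computations of the spectral gap support this for the TASEP~\cite{GS} and the ASEP~\cite{Kim}. Schmid and Sly~\cite{SS} proved it for the TASEP, through its representation by last passage percolation. That representation is lost as soon as backward or longer jumps are allowed. The logarithmic Sobolev inequality of~\cite{LY} gives the general bound $O(n^2\log n)$, and we know of no bound $o(n^2)$ on the mixing time outside the TASEP. We show that the mixing time is $n^{3/2}$ up to logarithmic factors for every irreducible law of finite range with nonzero mean (Theorem~\ref{thm:mix}). We also bound the relaxation time by $Cn^{3/2}$ (Theorem~\ref{thm:rel}).

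Part of our argument resembles an idea that Ayyer and Ramassamy~\cite{AR} use for the Hilbert-Galton board, a relative of coupling from the past~\cite{PW}. They run their irreversible chain on the same Poisson clocks as a stationary version. Once enough shifts have occurred, the state is a function of the clocks alone, so stationarity identifies its law. We use a partial grand coupling. After time of order $n^{3/2}$, the state of the TASEP is a function of the clocks and of the heights at a few sites at an earlier time. A large set of earlier states therefore leads to the same outcome, and stationarity bounds the probability of that outcome from above. A total collapse fails with probability of order one on this time scale, whereas the partial collapse can be made to fail with extremely small probability (Theorem~\ref{thm:reg}). The resulting estimate is strong enough to survive a change of dynamics, which is paid for with entropy (Proposition~\ref{prop:entropy}).

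Several other ingredients come from earlier work. Comparing exclusion processes through a sector condition is due to Sethuraman~\cite{Set}. Quastel and Valk\'o~\cite{QV} used it to transfer the $t^{1/3}$ law for the diffusivity on $\Z$ from the TASEP to finite-range laws. That comparison concerns the process in equilibrium, and Proposition~\ref{prop:entropy} is a version of it for arbitrary initial states. The description of a growth profile by a few patches goes back to Hammond~\cite{Ham}, and absolute continuity for general initial data in the scaling limit to Sarkar and Vir\'ag~\cite{SV}. We also adapt the comparison of increments of Cator and Pimentel~\cite{CP}, the count of disjoint geodesics of Basu, Hoffman and Sly~\cite{BHS}, and the covering inequality of Benjamini and Schramm~\cite{BS}.

\subsection*{Organization of the paper}
Section~\ref{sec:results} defines the chains and states the results. In Section~\ref{sec:tasep} we construct the partial grand coupling of the TASEP. In Section~\ref{sec:comparison} we compare the other chains with the TASEP and bound their relaxation and mixing times.

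\section{Statement and discussion of the results}
\label{sec:results}

\subsection{The chains and their mixing times}

Fix $0<\kappa\le1/2$ and assume throughout that $\rho:=N/n\in[\kappa,1-\kappa]$. Let $\Omega$ be the set of $\eta\in\{0,1\}^{\Z_n}$ with $N$ particles, let $\nu$ be the uniform measure on $\Omega$, and let $\|\cdot\|$ be the norm of $L^2(\nu)$. Write $\eta^{x,y}$ for $\eta$ with the contents of $x$ and $y$ exchanged, and $|\eta-\eta'|$ for the Hamming distance. Set
\[
A_{x,y}g(\eta)=\eta_x(1-\eta_y)\bigl(g(\eta^{x,y})-g(\eta)\bigr),\qquad
\nabla_xg(\eta)=g(\eta^{x,x+1})-g(\eta),
\]
and $\D(g)=\sum_x\|\nabla_xg\|^2$. The generator of the TASEP is $L_0=\sum_xA_{x,x+1}$.

\begin{defn}
\label{def:adm}
Fix $b>0$ and integers $R,K\ge1$. A Markov generator $L$ on $\Omega$ is \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item We have $L=bL_0+\sum_{x\in\Z_n}B_x$, where
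\[
B_xg(\eta)=\sum_{\eta'}\beta_x(\eta,\eta')\bigl(g(\eta')-g(\eta)\bigr)
\]
and $\nu(B_xg)=0$ for all $g$. The coefficients $\beta_x(\eta,\eta')$ lie in $[-K,K]$, and vanish unless $\eta$ and $\eta'$ agree outside $\{x,\dots,x+R\}$.
\item For all real $g$, we have $-\nu(gLg)\ge\D(g)/K$.
\end{enumerate}
\end{defn}

An admissible chain is irreducible, with stationary distribution $\nu$.

\begin{ex}
\label{ex:finite}
Let $p$ have finite support generating the group $\Z$, and let $b=\sum_yyp(y)>0$. Negative drift is covered by reflection. The exclusion process $L=\sum_{x,y}p(y)A_{x,x+y}$ is admissible. Indeed, $\nu(A_{x,y}g)=\nu((\eta_y-\eta_x)g)$, so condition (1) holds with
\[
B_x=\sum_{y>0}p(y)\Bigl(A_{x,x+y}-\sum_{i=x}^{x+y-1}A_{i,i+1}\Bigr)
+\sum_{y>0}p(-y)\Bigl(A_{x+y,x}+\sum_{i=x}^{x+y-1}A_{i,i+1}\Bigr).
\]
Condition (2) holds because an adjacent transposition is a product of boundedly many nearby transpositions $(z,z+y)$ with $p(y)>0$.
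\end{ex}

\begin{ex}
Let $c_x:\Omega\to[0,K]$ satisfy $c_x(\eta)=c_x(\eta^{x,x+1})$. Then $L=bL_0+\sum_xc_x\nabla_x$ is admissible when $K\ge4/b$. The rates may depend on the site and on the whole configuration.
\end{ex}

Let $P_t=e^{tL}$, and let $\tmix$ be the first time at which $P_t(\eta,\cdot)$ is within total variation distance $1/4$ of $\nu$ for every $\eta$. Let $\trel$ be the first time at which $\|P_tg\|\le\|g\|/2$ for every $g$ of mean zero. From now on, $c,C,C_1,\dots$ denote positive constants depending only on $\kappa,b,R,K$, and $n$ is large in terms of these parameters.

\begin{thm}
\label{thm:mix}
Every admissible chain, and in particular the ASEP and every exclusion process of Example~\ref{ex:finite}, satisfies
\[
c\,\frac{n^{3/2}}{\log n}\le\tmix\le Cn^{3/2}(\log n)^{17}.
\]
\end{thm}

\begin{thm}
\label{thm:rel}
Every admissible chain satisfies
\[
c\,\frac{n^{3/2}}{\log n}\le\trel\le Cn^{3/2}.
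\]
\end{thm}

Applying the upper bound to an eigenfunction gives the following.

\begin{cor}
Every nonzero eigenvalue of an admissible generator has real part at most $-cn^{-3/2}$.
\end{cor}

\begin{rem}
Theorem~\ref{thm:mix} determines the exponent $3/2$. We expect that the logarithmic factors can be removed, but we do not prove this. Since $L$ need not be normal, the lower bound on $\trel$ does not by itself produce an eigenvalue with real part of order $n^{-3/2}$.
\end{rem}

\subsection{The partial grand coupling and the comparison}

The principle behind the proof is the following lemma. Its case $a=1$ is the grand coupling argument described in the introduction.

\begin{lem}
\label{lem:partial}
Let $\Phi:\Omega\to\Omega$ be a random map with $\E\,\nu(\Phi^{-1}(\eta))=\nu(\eta)$ for all $\eta$. Let $\zeta$ be a random state, and let $G$ be an event on which $\nu(\Phi^{-1}(\Phi(\zeta)))\ge a$. Then for all $A\subset\Omega$,
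\[
\Prob(\{\Phi(\zeta)\in A\}\cap G)\le\nu(A)/a.
\]
\end{lem}

\begin{proof}
On $\{\Phi(\zeta)=\eta\}\cap G$ we have $\nu(\Phi^{-1}(\eta))\ge a$. Apply Markov's inequality and sum over $\eta\in A$.
\end{proof}

We abbreviate
\[
T=n^{3/2},\qquad\lambda=\log n.
\]
Lemma~\ref{lem:partial} leads to an upper bound on the transition probabilities of the TASEP.

\begin{thm}
\label{thm:reg}
For all $\eta\in\Omega$, $A\subset\Omega$ and $u>0$,
\[
e^{2TL_0}(\eta,A)\le n^3e^{-u}+\exp(u\lambda^{15})\,\nu(A).
\]
\end{thm}

Let $Q_t=e^{tbL_0}$. For a probability measure $\mu=f\nu$, let $H(\mu)=\nu(f\log f)$. The next statement says that an admissible chain can do much better than the TASEP at increasing an observable only by dissipating entropy.

\begin{prop}
\label{prop:entropy}
Let $L$ be admissible and $\mu_t=\mu_0P_t$. Let $F>0$ satisfy $|\log F(\eta)-\log F(\eta')|\le|\eta-\eta'|/2$ for all $\eta,\eta'$. Then
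\[
\mu_t(\log F)\le\max_\eta\log Q_tF(\eta)+C\bigl(H(\mu_0)-H(\mu_t)\bigr).
\]
\end{prop}

Apart from classical inequalities, we use two external inputs. One consists of the one-point estimates for last passage percolation recalled in Section~\ref{subsec:line}. The other is the theorem of~\cite{SS} that the TASEP has mixing time of order $n^2\min(N,n-N)^{-1/2}$.

\section{The partial grand coupling of the TASEP}
\label{sec:tasep}

In this section we prove Theorem~\ref{thm:reg}. It is trivial for $u\le3\lambda$. It is also trivial for $u>n/\lambda^5$, since $\nu(\eta)\ge2^{-n}$. We therefore assume that
\begin{equation}
\label{eq:u}
3\lambda\le u\le n/\lambda^5.
\end{equation}

\subsection{Heights and paths}

A \emph{height function} of $\eta$ is a function $h$ on $\Z$ with $h(x)-h(x-1)=1-2\eta_x$. It satisfies $h(x+n)=h(x)+mn$, where $m=1-2\rho$ is its \emph{slope}. We will vary the number of particles slightly, so the estimates of this subsection and the next two are uniform over $|m|\le1-\kappa$.

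Attach a Poisson clock of rate $1$ to each site of $\Z_n$, and extend the clocks periodically to $\Z$. When the clock at $x$ rings, replace $h(x)$ by $\min(h(x-1),h(x+1))+1$. This realizes the TASEP from all initial states at once. A ring sorts the pair $(\eta_x,\eta_{x+1})$, so the Hamming distance between two copies never increases.

A \emph{path} $\gamma$ from $(y,s)$ to $(x,t)$ consists of sites $y=z_0,\dots,z_k=x$ with $|z_i-z_{i-1}|=1$ and times $s=t_0\le\dots\le t_{k+1}=t$. We identify it with the union of the segments $\{z_i\}\times[t_i,t_{i+1}]$, and write $|\gamma|=k$. It is \emph{open} if it contains no ring. Let $d(y,s;x,t)$ be the least value of $|\gamma|$ over such open paths. Induction on the rings gives the variational formula (see also~\cite{Sep})
\begin{equation}
\label{eq:var}
h_t(x)=\min_y\{h_s(y)+d(y,s;x,t)\}.
\end{equation}
An open path achieving this minimum is \emph{optimal} for $h_s$, and its starting site is a \emph{root} of $x$. The function $d$ does not increase when the time interval is shrunk, because the discarded jumps can be made at its ends.

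For a path from $(y,s)$ to $(x,t)$, define its \emph{deviation} and its \emph{excess} by
\[
\Delta=x-y-m(t-s),\qquad
\exc(\gamma)=|\gamma|-m(x-y)-\tfrac12(1-m^2)(t-s).
\]
Both are additive under concatenation. Let $X(y,s;x,t)$ be the least excess of an open path. We write $d^\Z$ and $X^\Z$ for the same quantities on the \emph{line}, that is, when all sites of $\Z$ have independent clocks.

\subsection{From the line to the cycle}
\label{subsec:line}

Let $G(a,a')$ be the last passage time to $(a,a')$ with independent mean one exponential weights. It is distributed as the largest eigenvalue of a complex Wishart matrix~\cite{Joh}. Let $a/a'$ stay in a compact subset of $(0,\infty)$, and put $W=a^{-1/3}(G(a,a')-(\sqrt a+\sqrt{a'})^2)$. Then $\Prob(|W|\ge z)\le Ce^{-cz}$ for $0\le z\le a^{2/3}$~\cite{LR}. If $a\to\infty$ and $a/a'$ converges, then $W$ converges in law to a positive multiple of a Tracy--Widom variable, whose support is the real line~\cite{Joh,Jst}.

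\begin{lem}
\label{lem:line}
Write $X^\Z=X^\Z(0,0;x,t)$ and $\Delta=x-mt$, and let $z\ge0$.
\begin{enumerate}
\item For all $x$ and $t\ge0$,
\[
\Prob\Bigl(X^\Z\le c\min\Bigl(\frac{\Delta^2}{1+t},|\Delta|\Bigr)-z(1+t)^{1/3}\Bigr)\le Ce^{-cz}.
\]
\item If $t\ge1$ and $|\Delta|\le\kappa t/2$, then $\Prob(X^\Z\ge\Delta^2/(2t)+zt^{1/3})\le Ce^{-cz}$.
\item If $t\ge C$ and $|\Delta|\le\kappa t/2$, then $\Prob(X^\Z\ge3t^{1/3})\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $d^\Z(0,0;\cdot,t)$ is the height of the TASEP with step initial condition. Hence, for $k>|x|$ of the same parity as $x$,
\[
\Prob(d^\Z(0,0;x,t)\ge k)=\Prob\bigl(G(\tfrac{k+x}2,\tfrac{k-x}2)\le t\bigr).
\]
The centering of $G$ is $k+\sqrt{k^2-x^2}$, which equals $t$ at $k_*=(t^2+x^2)/(2t)$. Moreover $X^\Z=d^\Z-k_*+\Delta^2/(2t)$. For $t\ge1$ and $|x|\le(1-\kappa/4)t$, the cited results therefore give all three claims as long as $z\le ct^{2/3}$. Larger $z$ are covered by the bounds $|x|\le d^\Z\le|x|+2\Pi$, where $\Pi$ is the number of rings at site $0$ up to time $t$. In the remaining cases of (1), the bound $d^\Z\ge|x|$ gives $X^\Z\ge c|\Delta|-C$.
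\end{proof}

We call two paths \emph{disjoint} if their projections to the cylinder $\Z_n\times\mathbb R$ are disjoint.

\begin{lem}
\label{lem:cover}
Consider a family of paths over a fixed time interval, specified by a finite set of allowed triples $(y,x,|\gamma|)$. Let $\pi$ be the probability that it contains an open path on the line. Then, for the periodic clocks, it contains $q$ pairwise disjoint open paths with probability at most $\pi^q$.
\end{lem}

\begin{proof}
Rounding the jump times to a fine dyadic grid preserves openness and disjointness. By monotone convergence, we may thus assume that paths jump only at grid times. Call the product of a site and a grid interval a cell, and call it open if it contains no ring. Only finitely many cells are involved.

A path uses at most one cell from each class of translates by $n\Z$. Given the cells outside one class, the existence of an open path is either certain, or equivalent to the existence of an open cell in some subset of the class. This becomes more likely when the identical cells of the class are made independent. Treating the classes one at a time proves the case $q=1$. The general case follows from the BK inequality~\cite{BK} for the independent cells of the cylinder.
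\end{proof}

\begin{lem}
\label{lem:lower}
Let $1\le t\le T$ and $z\ge0$. Outside an event of probability $Cn^2e^{-cz}$, every open path from time $0$ to time $t$ satisfies
\[
\exc(\gamma)\ge c\min(\Delta^2/t,|\Delta|)-zt^{1/3}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cover}, part (1) of Lemma~\ref{lem:line} holds for the periodic clocks. Take $c$ small enough in the statement. For given endpoints, the inequality then fails with probability at most $C\exp(-c'z-c't^{-1/3}\min(\Delta^2/t,|\Delta|))$. The sum over starting sites is at most $Ct^{2/3}e^{-c'z}\le Cne^{-c'z}$, and there are $n$ final sites modulo $n$.
\end{proof}

For upper bounds we use the fact that, over short times, an optimal path does not feel the periodicity.

\begin{lem}
\label{lem:corridor}
Let $C\le\tau\le T/\lambda$ and $|x-m\tau|\le2\tau^{2/3}$. The clocks of the cycle and of the line can be coupled so that $X(0,0;x,\tau)\le X^\Z(0,0;x,\tau)$ outside an event of probability
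\[
C\tau\exp\bigl(-c\min(n^2\tau^{-4/3},n\tau^{-1/3})\bigr).
\]
\end{lem}

\begin{proof}
The corridor $\{(z,t):|z-mt|<n/3\}$ projects injectively to the cylinder, so the two families of clocks can be made to agree on it. It suffices to show that a minimizing path on the line stays in the corridor. Otherwise it contains a point $(z,t)$ with $n/3\le|z-mt|\le n/3+1$. With $t_-=\lfloor t\rfloor$ and $t_+=\min(t_-+1,\tau)$, we then have
\[
X^\Z(0,0;x,\tau)\ge X^\Z(0,0;z,t_-)+X^\Z(z,t_+;x,\tau)-1.
\]
There are $O(\tau)$ choices of $(z,t_-)$, and both terms on the right have $|\Delta|\ge n/4$. Put $r=\min(n^2/\tau,n)$, so that $r\tau^{-1/3}\ge\lambda$. By parts (1) and (2) of Lemma~\ref{lem:line}, outside an event of probability $C\tau\exp(-cr\tau^{-1/3})$, all such terms are at least $cr$ and the left side is less than $cr$. This is a contradiction.
\end{proof}

\subsection{Coupling with two stationary versions}

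\begin{lem}
\label{lem:optimal}
Fix a slope $m$. Outside an event of probability $Cn^2e^{-u}$, every path from time $0$ to time $T$ which is optimal for some height function of slope $m$ satisfies
\[
\exc(\gamma)\le C_1u\sqrt n,\qquad|\Delta|\le C_2n\sqrt u.
\]
\end{lem}

\begin{proof}
First fix $x,y$ with $|x-y-mT|\le n$. Let $M=\lceil u^{3/2}\rceil$ and $\tau=T/M$, and consider the points $(\lfloor y+i(x-y)/M\rfloor,i\tau)$ for $0\le i\le M$. The deviation between consecutive points is at most $n/M+1\le2\tau^{2/3}$. By~\eqref{eq:u}, Lemma~\ref{lem:corridor} applies to each of the $M$ pieces, with total failure probability at most $CT\exp(-c\min(u^2,\sqrt{nu}))\le e^{-u}$.

The $M$ excesses on the line are independent. After division by $\tau^{1/3}$, they have uniformly exponential upper tails by Lemma~\ref{lem:line}(2). By Chernoff's bound, their sum is at most $CM\tau^{1/3}\le C_1u\sqrt n$ with probability at least $1-e^{-M}$. A union bound now shows that, outside an event of probability $Cn^2e^{-u}$,
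\[
X(y,0;x,T)\le C_1u\sqrt n\quad\text{whenever }|x-y-mT|\le n.
\]

Let $\gamma$ go from $(y,0)$ to $(x,T)$ and be optimal for $h$. Choose $y'\in y+n\Z$ with $|x-y'-mT|\le n$. Since $h(y')-h(y)=m(y'-y)$, optimality gives $\exc(\gamma)\le X(y',0;x,T)\le C_1u\sqrt n$. Lemma~\ref{lem:lower} with $z=Cu$ then yields $\min(\Delta^2/T,|\Delta|)\le Cu\sqrt n$. The right side is smaller than $T$, and the bound on $\Delta$ follows.
\end{proof}

Put $j=\lceil2C_2\sqrt{un}\rceil$, which is $o(n)$. Let $\eta_t$ be the TASEP with $N$ particles started from an arbitrary state. Let $\eta^\pm_t$ be stationary versions with $N\pm j$ particles, driven by the same clocks.

\begin{lem}
\label{lem:sandwich}
Outside an event of probability $Cn^2e^{-u}$, we have $\eta^-_T\le\eta_T\le\eta^+_T$ at every site.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:optimal} to the slopes $m$ and $m\mp2j/n$. Let $h,h^+$ be the heights of $\eta,\eta^+$. Let $y$ be a root of $x$ for $h_0$, and $y^+$ a root of $x-1$ for $h^+_0$. Then
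\[
y^+-y\ge2j\sqrt n-2C_2n\sqrt u-1>0,
\]
so the two optimal paths meet. Exchanging their final parts and using~\eqref{eq:var} gives $h_T(x-1)+h^+_T(x)\le h_T(x)+h^+_T(x-1)$. This says that $\eta_T\le\eta_T^+$ at $x$. The other inequality is proved in the same way.
\end{proof}

For an arc $I\subset\Z_n$, let $S_\eta(I)=\sum_{x\in I}(\eta_x-\rho)$. We measure the roughness of $\eta$ by
\[
V_k(\eta)=\max\sum_i\frac{S_\eta(I_i)^2}{|I_i|},
\]
where the maximum is over families of at most $k$ disjoint nonempty arcs.

\begin{lem}
\label{lem:rough}
For each $k\ge1$, we have $V_k(\eta_T)\le C(k\lambda+u)$ outside an event of probability $Cn^2e^{-u}$.
\end{lem}

\begin{proof}
Define $S^\pm$ and $V_k^\pm$ from $\eta_T^\pm$, centering at the densities $(N\pm j)/n$. Under the Bernoulli product measure of that density, Hoeffding's inequality gives $\E\exp(S^\pm(I)^2/|I|)\le3$, and disjoint arcs are independent. The law of $\eta_T^\pm$ is uniform, so it is at most $n+1$ times this product measure. There are at most $(n^2+1)^k$ families of arcs. Hence
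\[
\Prob(V_k^\pm\ge3k\lambda+u)\le(n+1)e^{-u}.
\]
On the event of Lemma~\ref{lem:sandwich}, we have $|S_{\eta_T}(I)|\le\max_\pm|S^\pm(I)|+j|I|/n$. Therefore $V_k(\eta_T)\le2V_k^++2V_k^-+2j^2/n$, and $j^2/n\le Cu$.
\end{proof}

\subsection{The number of roots}

We now show that few roots suffice to serve all sites.

\begin{lem}
\label{lem:disjoint}
Let $k=\lceil u\lambda^{12}\rceil$. With probability at least $1-e^{-u}$, there are no $k$ pairwise disjoint open paths from time $0$ to time $T$ which all have excess at most $C_1u\sqrt n$.
\end{lem}

\begin{proof}
We may assume $C_1\ge1$. Cut $[0,T]$ into $M=\lceil(5C_1u)^{3/2}\rceil$ slabs of duration $\tau=T/M$. Put $\sigma=\tau^{1/3}$ and $w=\lfloor\sigma^2/\lambda^4\rfloor$. Then $\sigma^2$ is of order $n/u$, and $w\ge c\lambda$ by~\eqref{eq:u}. We first study the slab $[0,\tau]$.

Let $\zeta\ge0$ be the least number such that all open paths across the slab have excess at least $-\zeta\sigma$. Lemma~\ref{lem:lower} gives $\Prob(\zeta>z)\le Cn^2e^{-cz}$. It also shows that, outside an event of probability $n^{-11}$,
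\begin{equation}
\label{eq:slab}
\zeta\le C\lambda,\quad\text{and every open path with $|\Delta|\ge\sigma^2\lambda$ has $\exc(\gamma)>\sigma$.}
\end{equation}

Up to translation by $n\Z$, the pairs of endpoints with $|\Delta|<\sigma^2\lambda$ are covered by $C(n/w)(\sigma^2\lambda/w)\le Cu\lambda^9$ pairs $(J,J')$ of intervals of length at most $w$. We claim that, on the line, an open path from $J$ to $J'$ with excess at most $\sigma$ exists with probability at most $1-c$.

To see this, put $\tau'=w^{3/2}$. Choose $y_0$ and $x_0$ so that the deviations from $(y_0,-\tau')$ to $J\times\{0\}$, and from $J'\times\{\tau\}$ to $(x_0,\tau+\tau')$, are at most $w+1$. We have $\sqrt w\le\sigma/\lambda^2$. By Lemma~\ref{lem:line}(2) with $z=\lambda^{3/2}$, all of these at most $2w$ connections have least excess at most $\sigma/2$, with probability $1-o(1)$. In that case, a path as in the claim forces $X^\Z(y_0,-\tau';x_0,\tau+\tau')\le2\sigma$. The claim now follows from Lemma~\ref{lem:line}(3).

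By Lemma~\ref{lem:cover}, outside an event of probability $n^{-11}$, no pair $(J,J')$ is joined by $C\lambda$ disjoint open paths of excess at most $\sigma$. Call the slab \emph{good} if this and~\eqref{eq:slab} hold. In a good slab, any family of disjoint open paths has at most $Cu\lambda^{10}$ members of excess at most $\sigma$.

Let $Y\sigma$ be the least possible average excess of $k$ disjoint open paths across the slab, with $Y=\infty$ if there are none. We always have $Y\ge-\zeta$. In a good slab,
\[
Y\ge1-\frac{Cu\lambda^{10}}k(1+C\lambda)\ge\frac12.
\]
For a small constant $\theta>0$ we have $\E e^{2\theta\zeta}\le Cn^2$. The Cauchy--Schwarz inequality then gives
\[
\E e^{-\theta Y}\le e^{-\theta/2}+Cn\cdot n^{-5}\le e^{-\theta/3}.
\]

The variables $Y_1,\dots,Y_M$ of the different slabs are independent. Thus $\sum_iY_i>M/4$ outside an event of probability $e^{-\theta M/12}\le e^{-u}$. In that case, any $k$ disjoint open paths from time $0$ to time $T$ have average excess greater than $M\sigma/4=M^{2/3}\sqrt n/4>C_1u\sqrt n$.
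\end{proof}

\begin{lem}
\label{lem:roots}
Let $k=\lceil u\lambda^{12}\rceil$. Outside an event of probability $Cn^2e^{-u}$, the following holds for every height function $h$ of slope $m$ at time $0$. There is an $n$-periodic set $\cR\subset\Z$, with fewer than $k$ points per period, which contains a root of every site at time $T$.
\end{lem}

\begin{proof}
Choose $\cR$ minimal among periodic sets containing a root of every site. For each class $r+n\Z$ in $\cR$, minimality gives a site $x_r$ all of whose roots in $\cR$ lie in that class. Let $\gamma_r$ be an optimal path to $x_r$ starting in $r+n\Z$.

Suppose that the paths of two different classes are not disjoint. After a translation by $n\Z$, they share a point. Both reach this point at the same cost, counting the initial height, since otherwise one of them could be improved. Exchanging their initial parts gives $x_r$ a root in the other class, which is impossible. So the paths $\gamma_r$ are pairwise disjoint, and Lemmas~\ref{lem:optimal} and~\ref{lem:disjoint} bound their number.
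\end{proof}

\subsection{The set of states with the same outcome}

By~\eqref{eq:var}, raising the initial heights away from $\cR$ does not change the outcome. The next lemma shows that there are many ways to do so.

\begin{lem}
\label{lem:basin}
Let $h$ be a height function of $\eta\in\Omega$. Let $\cR$ be a nonempty $n$-periodic set with at most $k$ points per period. Let $\mathcal B$ be the set of $\eta'\in\Omega$ having a height function $h'$ with $h'\ge h$ everywhere and $h'=h$ on $\cR$. Then
\[
\nu(\mathcal B)\ge\exp\bigl(-C\lambda(k\lambda+V_k(\eta))\bigr).
\]
\end{lem}

\begin{proof}
It suffices to bound the probability of $\mathcal B$ under the Bernoulli$(\rho)$ product measure, of which $\nu$ is a conditioning. Under this measure, $h'$ is a random walk with mean step $m$, and the gaps between consecutive points of $\cR$ are independent.

Consider one gap, say $[0,\ell]$. Put $a^2=1+\max_IS_\eta(I)^2/|I|$, the maximum being over arcs $I\subset(0,\ell]$. The sum of $a^2$ over the gaps of a period is at most $k+V_k(\eta)$. So we need only show that the walk started at $h(0)$ stays above $h$ and ends at $h(\ell)$ with probability at least $\exp(-C\lambda(\lambda+a^2))$. Within the gap,
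\begin{equation}
\label{eq:holder}
|h(z)-h(z')-m(z-z')|\le2a\sqrt{|z-z'|}.
\end{equation}

Let $\ell_0=\lceil256a^2/\kappa^2\rceil$. If $\ell\le4\ell_0$, the walk equals $h$ with probability at least $\kappa^{4\ell_0}$, which is enough. Otherwise, take as checkpoints the sites $2^i\ell_0$ and $\ell-2^i\ell_0$, for all $i\ge0$ with $2^i\ell_0\le\ell/3$. There are at most $C\lambda$ of them. Write $D(z)=\min(z,\ell-z)$, and require that at each checkpoint
\[
h'(z)=h(z)+2\bigl\lceil4a\sqrt{D(z)}\bigr\rceil.
\]

Consider two consecutive checkpoints, at distance $\ell'\ge\ell_0$. Both satisfy $\ell'/4\le D(z)\le2\ell'$. By~\eqref{eq:holder}, the chord joining the two required values lies above $h$. The required increment has the right parity, and differs from $m\ell'$ by at most $16a\sqrt{\ell'}\le\kappa\ell'$. The standard lower bound for binomial probabilities shows that it has probability at least $(n+1)^{-1}e^{-Ca^2}$. Given the increment, the steps are exchangeable, and some cyclic rotation of them stays weakly above the chord. The walk therefore does so with conditional probability at least $1/n$.

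On each of the two end pieces, of length $\ell_0$, the required increment differs from $m\ell_0$ by at most $\kappa\ell_0$, so it is feasible. Require the walk to make all of its up steps first. This is the highest path with the given endpoints, so it lies above $h$, and it has probability at least $\kappa^{\ell_0}$. Multiplying these bounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $k=\lceil u\lambda^{12}\rceil$. Let $\Phi:\Omega\to\Omega$ be the map given by the clocks in $[T,2T]$, so that $\eta_{2T}=\Phi(\eta_T)$. By stationarity, it satisfies the hypothesis of Lemma~\ref{lem:partial}.

Let $G$ be the event that the conclusion of Lemma~\ref{lem:rough} holds, and that the conclusion of Lemma~\ref{lem:roots} holds for the time interval $[T,2T]$. Then $\Prob(G^c)\le Cn^2e^{-u}\le n^3e^{-u}$. On $G$, take the set $\cR$ for $h_T$, and the corresponding set $\mathcal B$ of Lemma~\ref{lem:basin}. By~\eqref{eq:var}, every state of $\mathcal B$ has the same image under $\Phi$ as $\eta_T$. Hence
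\[
\nu\bigl(\Phi^{-1}(\Phi(\eta_T))\bigr)\ge\exp\bigl(-C\lambda(k\lambda+u)\bigr)\ge\exp(-u\lambda^{15}),
\]
and Lemma~\ref{lem:partial} gives the result.
\end{proof}

\section{Comparison with the TASEP}
\label{sec:comparison}

Let $L$ be admissible. For $x\in\Z_n$, call two states equivalent if they agree outside $\{x,\dots,x+R\}$. Each class $\cC$ has at most $2^{R+1}$ elements and is connected by the exchanges $\eta\mapsto\eta^{z,z+1}$ with $x\le z<x+R$. Each nontrivial exchange is a move of the TASEP in one of its two directions. Writing $\osc g=\max_\cC g-\min_\cC g$, we therefore have
\begin{equation}
\label{eq:osc}
(\osc g)^2\le C\sum_{\eta\in\cC}\sum_{z=x}^{x+R-1}\eta_z(1-\eta_{z+1})\,(\nabla_zg(\eta))^2.
\end{equation}
Applying $\nu(B_xg)=0$ to $g\mathbf 1_\cC$ gives $\sum_\cC B_xg=0$. We may thus subtract a constant from $f$ to obtain
\begin{equation}
\label{eq:local}
\Bigl|\sum_{\eta\in\cC}f(\eta)B_xg(\eta)\Bigr|\le C\osc f\,\osc g.
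\end{equation}

\subsection{Relaxation time}

\begin{lem}
\label{lem:duhamel}
For all $g$ and $t$,
\[
\|P_tg-Q_tg\|^2\le C\min\bigl(\|g\|^2-\|P_tg\|^2,\ \|g\|^2-\|Q_tg\|^2\bigr).
\]
\end{lem}

\begin{proof}
We may assume that $g$ is real. Summing~\eqref{eq:local} over classes and over $x$, and using~\eqref{eq:osc}, gives $|\nu(f\,(L-bL_0)g)|\le C\D(f)^{1/2}\D(g)^{1/2}$. By Duhamel's formula,
\[
|\nu(f\,(P_t-Q_t)g)|\le C\Bigl(\int_0^t\D(Q_s^*f)\,ds\Bigr)^{1/2}\Bigl(\int_0^t\D(P_sg)\,ds\Bigr)^{1/2}.
\]
Both $L$ and $bL_0$ have Dirichlet form at least $c\D$. So the first integral is at most $C\|f\|^2$, and the second is at most $C(\|g\|^2-\|P_tg\|^2)$. Exchanging the roles of $P$ and $Q$ gives the other bound.
\end{proof}

We also recall that every irreducible chain satisfies
\begin{equation}
\label{eq:relmix}
\trel\le4\tmix.
\end{equation}
Indeed, at time $4\tmix$ the total variation distance is at most $1/16$. The operator $g\mapsto P_tg-\nu(g)$ then has norm at most $1/8$ on $L^\infty$ and at most $2$ on $L^1$, hence at most $1/2$ on $L^2$.

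\begin{proof}[Proof of Theorem~\ref{thm:rel}]
By~\cite{SS} and~\eqref{eq:relmix}, there is $t_0\le CT$ such that $\|Q_{t_0}g\|\le1/2$ for every $g$ of mean zero and norm one. By Lemma~\ref{lem:duhamel}, the number $a=\|P_{t_0}g\|$ satisfies $a\le1/2+C\sqrt{1-a^2}$. Hence $a\le1-c$, and iterating gives the upper bound.

For the lower bound, let $t=T/\lambda$ and $a=\lfloor mt\rfloor$, and run the stationary TASEP. Set
\[
Z_x=h_t(x+a)-h_0(x)-ma-\tfrac12(1-m^2)t.
\]
The mean height grows at rate $2\rho(1-\rho)n/(n-1)\ge(1-m^2)/2$, so $\E Z_x\ge0$. By~\eqref{eq:var}, we also have $Z_x\le X(x,0;x+a,t)$. This last variable has $L^2$ norm at most $Ct$, and the exceptional event of Lemma~\ref{lem:corridor} has probability at most $Ct\exp(-c\lambda^{4/3})$. Together with Lemma~\ref{lem:line}(2), this gives
\[
\E|Z_x|\le2\,\E Z_x^+\le Ct^{1/3}=C\sqrt n\,\lambda^{-1/3}.
\]

Let $\theta=2\pi/n$ and $\xi(\eta)=n^{-1/2}\sum_xe^{i\theta x}\eta_x$. This function has mean zero and $\|\xi\|^2=\rho(1-\rho)n/(n-1)$. Its fourth moment is bounded, by Hoeffding's comparison of sampling with and without replacement~\cite{Hoe}. Summation by parts gives
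\[
e^{-i\theta a}\xi(\eta_t)-\xi(\eta_0)=\frac{e^{i\theta}-1}{2\sqrt n}\sum_{x\in\Z_n}e^{i\theta x}Z_x.
\]
The left side is thus $O(\lambda^{-1/3})$ in $L^1$ and bounded in $L^4$, so it is $o(1)$ in $L^2$. Conditioning on $\eta_0$ shows that $\|Q_{t/b}\xi\|=\|\xi\|-o(1)$. By Lemma~\ref{lem:duhamel}, $\|P_{t/b}\xi\|=\|\xi\|-o(1)$ as well. Hence $\trel\ge t/b$.
\end{proof}

\subsection{Mixing time}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Write $\mu_s=f_s\nu$. For $s>0$, the inequality $\log(a'/a)\le2(\sqrt{a'/a}-1)$ and Definition~\ref{def:adm} give
\begin{equation}
\label{eq:dissip}
\frac d{ds}H(\mu_s)=\nu(f_sL\log f_s)\le2\nu\bigl(\sqrt{f_s}\,L\sqrt{f_s}\bigr)\le-c\,\D(\sqrt{f_s}).
\end{equation}
Let $v_s=\log Q_{t-s}F$. The clocks do not increase Hamming distances, so $v_s$ satisfies the same Lipschitz bound as $\log F$. In particular $|\nabla_zv_s|\le1$. We have $\partial_sv_s=-be^{-v_s}L_0e^{v_s}$, and $e^a-1-a\ge a^2/3$ for $|a|\le1$. Therefore
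\begin{equation}
\label{eq:deriv}
\frac d{ds}\mu_s(v_s)\le\sum_x\nu(f_sB_xv_s)-\frac b3\sum_z\nu\bigl(f_s\,\eta_z(1-\eta_{z+1})(\nabla_zv_s)^2\bigr).
\end{equation}

Fix $x$ and a class $\cC$, and drop the index $s$. Put $\omega=\osc\sqrt f$ and $f_-=\min_\cC f$, so that $\osc f=\omega^2+2\omega\sqrt{f_-}$. Since $\osc v\le C$, inequality~\eqref{eq:local} gives, for every $0<\varepsilon<1$,
\[
\sum_\cC fB_xv\le C\varepsilon^{-1}\omega^2+\varepsilon f_-(\osc v)^2.
\]
Apply~\eqref{eq:osc} to both terms, and sum over classes and over $x$. Each bond is counted $R$ times. For a small constant $\varepsilon$, the second terms are absorbed by the last sum in~\eqref{eq:deriv}. We are left with
\[
\frac d{ds}\mu_s(v_s)\le C\D(\sqrt{f_s})\le-C\frac d{ds}H(\mu_s),
\]
where we used~\eqref{eq:dissip}. Integrating over $[0,t]$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
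The lower bound follows from Theorem~\ref{thm:rel} and~\eqref{eq:relmix}. For the upper bound, let $t=2T/b$, let $\mu_0$ be arbitrary, and write $\mu_t=f\nu$. Define
\[
\tilde f(\eta)=\sum_{\eta'\in\Omega}n^{-2|\eta-\eta'|}f(\eta'),\qquad F=\tilde f^{\,\beta},\qquad\beta=\lambda^{-16}.
\]
Then $\tilde f\ge f$ and $\nu(\tilde f)\le(1+n^{-2})^n\le2$. The function $\log F$ is Lipschitz with constant $2\beta\lambda\le1/2$, and $\nu(F>e^a)\le2e^{-a/\beta}$. Theorem~\ref{thm:reg} with $u=2a$ gives, for all $\eta$ and $a>0$,
\[
Q_t(\eta,\{F>e^a\})\le n^3e^{-2a}+2\exp(2a\lambda^{15}-a\lambda^{16})\le2n^3e^{-2a}.
\]
Hence $Q_tF\le3n^3$ everywhere. Since $\beta H(\mu_t)\le\mu_t(\log F)$, Proposition~\ref{prop:entropy} yields
\[
H(\mu_t)\le C_3\lambda^{16}\bigl(\lambda+H(\mu_0)-H(\mu_t)\bigr).
\]
Equivalently,
\[
H(\mu_t)-C_3\lambda^{17}\le\frac{H(\mu_0)-C_3\lambda^{17}}{1+(C_3\lambda^{16})^{-1}}.
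\]
Every distribution on $\Omega$ has entropy at most $n\log2$. After $C\lambda^{17}$ iterations, the chain therefore has a law $g\nu$ of entropy at most $H_*=C_3\lambda^{17}+1$.

Let $a=8(H_*+1)$, and write $g=g_1+g_2$ with $g_1=g\mathbf 1_{\{g\le e^a\}}$. Then $\|g_1\|^2\le e^a$ and $\nu(g_2)\le(H_*+1)/a=1/8$. After a further time $r\trel$, with $r$ an integer, the total variation distance to $\nu$ is at most
\[
\tfrac12\bigl\|P^*_{r\trel}(g_1-\nu(g_1))\bigr\|+\nu(g_2)\le2^{-r}e^{a/2}+\tfrac18.
\]
This is below $1/4$ for some $r\le C\lambda^{17}$. By Theorem~\ref{thm:rel}, the total time used is at most $CT\lambda^{17}$.
\end{proof}

\end{document}
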